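# OPTIMAL PARAMETER ESTIMATION FOR MULTISCALE SYSTEMS DRIVEN BY DETERMINISTIC CHAOS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a slow variable forced, on a time-scale $\epsilon^2$, by an unknown and unobserved uniformly hyperbolic map of the $d$-torus of smoothness $s$. The slow variable converges to a diffusion. We ask how accurately the coefficients of this diffusion can be recovered from one slow path on a fixed time interval. For expanding maps we prove that, up to arbitrarily small powers of $\epsilon$, the optimal errors are $\epsilon^{1+\gamma}$ for the diffusion matrix and $\epsilon^{\gamma}$ for the drift, where
$$\gamma=\max\{0,\ 2(s-1)/d-1/s\}.$$
The same exponent is attained for volume preserving Anosov diffeomorphisms, and it is the local optimum at suitable linear ones. Thus the accuracy set by the central limit theorem can be beaten if $2s(s-1)>d$, and cannot be if $2s(s-1)<d$. Above this threshold the drift can be estimated consistently on a bounded time interval, which is impossible for data generated by the limiting diffusion.

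## 1 Introduction

Stochastic models for molecular conformations, or for large scales in the atmosphere, are often fitted to data which contain no randomness. The noise in the model stands for fast chaotic motion that has been left unresolved. The aim of this paper is to find the best accuracy with which such a fit can be made, for a class of model problems.

Pavliotis and Stuart [22] studied the fitting of a homogenized equation to data from a two-scale diffusion. They showed that the standard estimators fail at the finest sampling rate and succeed after suitable subsampling. Later work treats more general systems [20], filtering of the data [1, 7], estimating equations that are stable under the homogenization limit [15], non-Brownian limits [2] and data-driven sampling rates [16]. These methods treat the fast process as a source of noise, to be averaged out. The last open problem listed in [22] is parameter estimation when the fast process is deterministic and chaotic.

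For deterministic systems the homogenization limit itself is well understood [8, 14, 19]. Diffusion coefficients can be computed very accurately when the map is known [26], and optimal rates for recovering a map from an orbit are studied in [10]; see also the survey [18]. We know of no earlier result that identifies the optimal rate for estimating the homogenized coefficients, or even a long-time average, of an unknown chaotic system.

Our model is
$$x_{n+1}=x_n+\epsilon v(y_n)+\epsilon^2\big(b+G(x_n)\alpha\big),\qquad y_{n+1}=f(y_n),\tag{1.1}$$
with $x_n\in\mathbb R^k$, $x_0=0$ and $y_n\in\mathbb T^d$. The point $y_0$ is drawn from the physical (SRB) measure $\mu$ of $f$, and $\mu(v)=0$. One step lasts a time $\epsilon^2$. As $\epsilon\to0$ the slow path converges in law to the solution of
$$dX=\big(b+G(X)\alpha\big)dt+\sqrt{2\Sigma}\,dW,\qquad 2\Sigma=C_0+\sum_{j\ge1}(C_j+C_j^T),\tag{1.2}$$
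where $C_j=\mu\big((v\circ f^j)\otimes v\big)$. The choice $G=-\nabla V$, $b=0$ gives the equation fitted in [22].

The matrix function $G$ is known. The map $f$, the forcing $v$ and the vectors $b\in\mathbb R^k$, $\alpha\in\mathbb R^p$ are unknown. We observe only $x_0,\dots,x_N$, where $N=[T/\epsilon^2]$ and $T$ is fixed.

Suppose for comparison that these $N$ observations came from (1.2). The best error for $\Sigma$ would be of order $N^{-1/2}\asymp\epsilon$. By Girsanov's theorem no estimator of the drift would be consistent. Deterministic data behave differently. Put
$$\gamma(s,d)=\max\Big\{0,\ \frac{2(s-1)}{d}-\frac1s\Big\}.\tag{1.3}$$
Informally, and for systems with a positive invariant density, our results are the following.

**Theorem 1.1.** *If $f$ and $v$ are of class $C^s$, then $\Sigma$ can be estimated with error $\epsilon^{1+\gamma}$ and the drift with error $\epsilon^\gamma$, up to logarithms.*

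**Theorem 1.2.** *No estimator improves these exponents.*

The estimator learns an approximate map from half of the data and uses it as a control variate on the other half. Learned control variates go back to Bakhvalov [3]; see also [27]. Our telescoping identity is of the kind used for Markov chains in [11, 12], and we reconstruct the hidden variable by delay coordinates [25].

The new difficulty is that chaos amplifies the error of the learned map exponentially, so that the usual control variate is useless. We overcome this by mollification. Its bias is small because of the transversality of stable and unstable directions, which also underlies linear response theory [9].

Section 2 defines the estimators and Section 3 explains the exponent (1.3) informally. The main results are stated in Section 4. Section 5 collects preliminary material and four propositions, which are proved in Section 6. The theorems are proved in Section 7, and Section 8 contains concluding remarks.

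Throughout, $d\ge2$ and $s>1$ is not an integer. The unknown $(f,v,b,\alpha)$ ranges over $\Theta=\mathcal C\times\{|b|+|\alpha|\le R\}$, where $\mathcal C$ is a set of pairs $(f,v)$.

**Assumptions 1.3.** There are $m\in\mathbb N$, $D\ge d$ and $c_0>0$ such that:

1. $\mathcal C$ is bounded in $C^s$. The maps in its $C^1$-closure are all expanding, or are all Anosov diffeomorphisms.
2. For each pair in this closure, $(v,v\circ f,\dots,v\circ f^{m-1})$ is an embedding of $\mathbb T^d$.
3. For each pair in $\mathcal C$ we have $\mu(v)=0$, $\Sigma\ge c_0I$, and $\mu(B(y,r))\ge c_0r^D$ for all $y$ and all $r\le1$.
4. $G$ is Lipschitz. For each $\beta\neq0$, the level sets of $x\mapsto G(x)\beta$ have Lebesgue measure zero.

The second condition says that the fast motion is visible in the slow variable. For generic diffeomorphisms it holds with a generic scalar $v$ and $m=2d+1$ [24, 25]. For any map it holds with generic $v$ when $k\ge2d+1$. One may take $D=d$ for expanding maps and for volume preserving Anosov maps. Dissipative Anosov maps are allowed, with a larger $D$.

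We write $a\lesssim a'$ if $a\le C(\log N)^Ca'$. A quantity is *negligible* if it is $O(N^{-K})$ for every $K$. All estimates are uniform over $\Theta$.

## 2 The Estimators

Put $w=v+\epsilon b$. For a trial value $\alpha'$ we can compute from the data
$$u_n(\alpha')=\frac{x_{n+1}-x_n}{\epsilon}-\epsilon G(x_n)\alpha'=w(y_n)+\epsilon G(x_n)(\alpha-\alpha').\tag{2.1}$$
Let $\Phi=(w,\dots,w\circ f^{m-1})$ and $\Phi^+=(w,\dots,w\circ f^{m})$. Set $\gamma=\gamma(s,D)$ and
$$h=N^{-1/D}\log^3N,\quad \ell=h\epsilon^{1/s},\quad M=\lceil\log^{5/4}N\rceil,\quad J=\lceil\log^{3/2}N\rceil,\quad g=\lceil\log^2N\rceil .$$
If $\gamma>0$, then
$$h^s/\ell\lesssim\epsilon^\gamma,\qquad \ell^{s-1}\lesssim\epsilon^{1+\gamma}.\tag{2.2}$$
In all cases $h^s\lesssim\epsilon^\gamma$.

**The pilot.** Round $x_n$, for $n\le N/2$, to a grid of mesh $N^{-s-1}$ with an independent uniform offset. Fix a finite list of elements of $\Theta$ that is $N^{-s-1}$-dense in the supremum norm. The *pilot* $(\bar f,\bar v,\bar b,\bar\alpha)$ is the first element of the list with the following property: every vector $(u_n(\bar\alpha),\dots,u_{n+m}(\bar\alpha))$ formed from the rounded values lies within $h^s$ of $\bar\Phi^+(\mathbb T^d)$. Bars denote objects built from the pilot. The element nearest to the truth has this property when $\epsilon$ is small.

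Choose a map $\bar\pi$ from a neighbourhood of $\bar\Phi(\mathbb T^d)$ to $\mathbb T^d$ such that $\bar\pi\circ\bar\Phi=\mathrm{id}$. It is obtained by patching local left inverses, regarded as maps into a Euclidean space containing $\mathbb T^d$, and projecting back onto $\mathbb T^d$. By compactness, the width of the neighbourhood and the $C^s$ norm of $\bar\pi$ are uniform.

**The block statistic.** Let $Q(u_0,\dots,u_M)$ be one of
$$Q^b=u_0,\qquad Q^\Sigma=(M-\tfrac12)S_M-\sum_{j=1}^{M-1}S_j,\qquad\text{where } S_j=\tfrac12(u_j-u_0)\otimes(u_j-u_0).$$
For the stationary sequence $u_j=w(y_j)+c$, with $c$ constant, $\mathbb ES_j=C_0-\frac12(C_j+C_j^T)$. Since the $C_j$ decay exponentially,
$$\mathbb EQ^b=\epsilon b+c,\qquad \mathbb EQ^\Sigma=\Sigma+\text{negligible}.\tag{2.3}$$

Given a block $u_0,\dots,u_{J+m-1}$, reconstruct the fast states by $z_j=\bar\pi(u_j,\dots,u_{j+m-1})$. Define
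$$P(z_0,\dots,z_J)=Q\big(\bar w(z_{J-M}),\dots,\bar w(z_J)\big),$$
$$P_j(z)=P(z_0,\dots,z_{j-1},z,\bar fz,\dots,\bar f^{J-j}z).$$
Thus $P_j$ follows the data before time $j$ and the pilot afterwards.

Let $K$ be a smooth kernel supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,[s]$. Write $K_\ell\psi(z)=\int K(a)\psi(z+\ell a)\,da$. If $\gamma>0$, set
$$Z=\int_{\mathbb T^d}P_0\,dz+\big[Q(u_{J-M},\dots,u_J)-P(z_0,\dots,z_J)\big]+\sum_{j=1}^J\big[K_\ell P_j(z_j)-K_\ell P_j(\bar fz_{j-1})\big].\tag{2.4}$$
The first term is the prediction of the pilot, and the others correct it. If $\gamma=0$, set simply $Z=Q(u_{J-M},\dots,u_J)$.

**The final estimators.** Let $t_i=\lceil N/2\rceil+2gi$ for $1\le i\le n_*$, where $n_*$ is maximal subject to $t_{n_*}+g\le N$. Compute $Z_i^b$ and $Z_i^\Sigma$ from the block of values $u_n(\bar\alpha)$ that starts at $n=t_i$. Put
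$$\widehat\Sigma=\frac1{n_*}\sum_iZ_i^\Sigma .$$
Let $(\hat b,\hat\alpha-\bar\alpha)$ be the least squares coefficients of $Z_i^b/\epsilon$ on $X_i=(I,G(x_{t_i}))$. If any step is undefined, the estimators are set to zero.

## 3 A Model Calculation

This section is heuristic and is not used in the proofs. Perturb one coordinate of the doubling map to
$$y\mapsto2y+\theta\sin(2\pi qy),\qquad q=2^j.$$
Each perturbed orbit stays within $O(\theta)$ of an unperturbed one. However, the logarithm of the Jacobian changes by about $\pi\theta q\cos(2\pi qy)$, and $\cos(2\pi qy)$ is just $\cos(2\pi y)$ evaluated $j$ steps later. Long-time averages therefore change by the much larger amount $\theta q$.

The perturbation goes unnoticed under three conditions.

- It must respect the smoothness bound: $\theta q^s\le1$.
- It must not show in empirical frequencies: $\theta q\le N^{-1/2}$.
- It must be hidden by the uncertainty $N^{-s/d}$ in a $C^s$ function between $N$ sample points, averaged over those points: $\theta\le N^{-s/d-1/2}$.

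The largest possible value of $\theta q$ is then $N^{-(1+\gamma)/2}$.

The same calculation suggests that merely simulating a fitted map gives an error $N^{-(s-1)/d}$. This beats $N^{-1/2}$ only when $s>1+d/2$. The true threshold is $s=\frac12(1+\sqrt{1+2d})$. For $d=100$ it is about $7.6$, instead of $51$.

## 4 Statement of Main Results

The first result bounds the error of the estimators of Section 2.

**Theorem 4.1.** *Let Assumptions 1.3 hold and let $\gamma=\gamma(s,D)$. There is $C$ such that, as $\epsilon\to0$,*
$$\inf_\Theta\ \mathbb P\Big(|\widehat\Sigma-\Sigma|\le\epsilon^{1+\gamma}|\log\epsilon|^C,\ \ |\hat b-b|+|\hat\alpha-\alpha|\le\epsilon^{\gamma}|\log\epsilon|^C\Big)\to1 .$$

For the lower bound, let $A$ be a symmetric positive definite integer matrix which defines an expanding map or an Anosov automorphism of $\mathbb T^d$. Examples are $2I$ and the cat map. Call a pair $(f,v)$ *centred* if $\mu(v)=0$.

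**Theorem 4.2.** *There is an open dense set of mean zero $v_0\in C^s$ with the following property. Suppose that $\mathcal C$ contains all centred pairs in some $C^s$-neighbourhood of $(A,v_0)$, and let $\gamma=\gamma(s,d)$. For each $\eta>0$ there is $c>0$ such that*
$$\liminf_{\epsilon\to0}\ \inf_{\widetilde\Sigma}\ \sup_\Theta\ \mathbb P\big(|\widetilde\Sigma-\Sigma|\ge c\,\epsilon^{1+\gamma+\eta}\big)\ge\tfrac14,$$
$$\liminf_{\epsilon\to0}\ \inf_{\tilde b}\ \sup_\Theta\ \mathbb P\big(|\tilde b-b|\ge c\,\epsilon^{\gamma+\eta}\big)\ge\tfrac14 .$$
*The infima are over all estimators, randomized or not. If $2s(s-1)<d$, one may take $\eta=0$.*

Together these theorems identify the optimal exponents.

**Corollary 4.3.** *Let $\mathcal C$ be a sufficiently small $C^s$-ball of centred pairs about such an $(A,v_0)$. Suppose that $(A,v_0)$ satisfies the embedding condition, that its $\Sigma$ is positive definite, and that Assumption 1.3(4) holds.*

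*If $A$ is expanding, the minimax exponents for $\Sigma$ and for the drift are exactly $1+\gamma(s,d)$ and $\gamma(s,d)$. If $A$ is Anosov, they converge to these values as the radius of the ball tends to zero.*

*In both cases the drift can be estimated uniformly consistently on $[0,T]$ if $2s(s-1)>d$, and cannot be if $2s(s-1)<d$.*

**Remark 4.4.** When $G$ is absent, the proof of Theorem 4.1 uses only that $\epsilon b=\mu(w)$ is bounded. It then shows that the ergodic average $\mu(w)$ can be estimated from $N$ values $w(y_n)$ with error $\lesssim N^{-(1+\gamma)/2}$. Above the threshold this is faster than the time average of the same data. For $C^\infty$ systems any power of $N$ can be reached, by taking $s$ large.

## 5 Preliminary Results

We use the following standard facts from hyperbolic dynamics [4, 5, 6, 13, 17, 21, 23]. The constants $C$ and $\lambda\in(0,1)$ are locally uniform in $f$ under a $C^s$ bound. By compactness they are uniform over $\mathcal C$.

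**(H1) Mixing.** Let $\mathcal F_n$ be generated by the itinerary, up to time $n$, with respect to a Markov partition. Then $y_n$ is within $C\lambda^j$ of an $\mathcal F_{n+j}$-measurable point, and
$$\big|\mathbb E[\varphi(y_{n+j})\mid\mathcal F_n]-\mu(\varphi)\big|\le C\lambda^j\|\varphi\|_{\rm Lip}.$$

**(H2) Regularity.** If $f$ is expanding, $\mu$ has a $C^{s-1}$ density bounded away from zero. The powers of the transfer operator $\mathcal L$ are uniformly bounded on $C^{s-1}$.

If $f$ is Anosov, the local stable and unstable manifolds are uniformly $C^s$. So are the restrictions of $f^n$ to the former and of $f^{-n}$ to the latter, for $n\ge0$. The conditional densities of $\mu$ on local unstable manifolds are uniformly $C^{s-1}$, as are those of Lebesgue measure on local stable manifolds. (These densities are infinite products of ratios of Jacobians along contracting orbits.)

**(H3) Equidistribution.** Let $\nu$ be a probability measure with a density bounded in $C^{s-1}$. In the Anosov case $\nu$ may also be a mixture of such densities on uniformly $C^s$ discs tangent to the unstable cone. Then
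$$|\nu(\varphi\circ f^n)-\mu(\varphi)|\le C\lambda^n\|\varphi\|_{\rm Lip}.$$

**(H4) Equilibrium states of $A$.** The pressure $\mathcal P$ is analytic on each Hölder space $C^\varrho(\mathbb T^d)$. The equilibrium state $\nu_\varphi$ is unchanged when a constant or a coboundary is added to $\varphi$, and $\nu_0$ is Lebesgue measure.

Under $\nu_\varphi$, a function $\psi$ has mean $D\mathcal P(\varphi)\psi$ and asymptotic variance $D^2\mathcal P(\varphi)(\psi,\psi)$. For mean zero functions and $i=2,3$,
$$D^i\mathcal P(0)(\psi_1,\dots,\psi_i)=\lim_{n\to\infty}\frac1n\int\prod_{a=1}^i\Big(\sum_{j<n}\psi_a\circ A^j\Big)dy .$$
In symbolic coordinates $\nu_0$ is a Markov measure. For small $\varphi$, the probability of a symbol under $\nu_\varphi$ is $1+O(\|\varphi\|_{C^\varrho})$ times its value under $\nu_0$. The same holds for its conditional probability given all later symbols.

**Lemma 5.1.** *Suppose that $\|E\|_{C^s}\le C$ and that $|E|\le\delta$ on an $h$-dense subset of $\mathbb T^d$. Then $\|E\|_\infty\le C'(\delta+h^s)$ and $\|DE\|_\infty\le C'\|E\|_\infty^{1-1/s}$.*

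*Proof.* The second bound is the interpolation inequality. It gives $\|E\|_\infty\le\delta+C'h\|E\|_\infty^{1-1/s}$, and the first bound follows by Young's inequality. ∎

**Lemma 5.2.** *For each $\delta_0>0$ there is $a_0>0$ such that the following hold with probability at least $1-\delta_0$, for small $\epsilon$:*
$$\max_n|x_n|\le a_0^{-1},\qquad \frac1{n_*}\sum_iX_i^TX_i\ge a_0I,$$
$$\max_{n,n'\le N/3}\big|(G(x_n)-G(x_{n'}))\beta\big|\ge a_0|\beta|\quad\text{for all }\beta .$$
*Also, for each $\omega>0$ there is $\tau>0$ such that, with probability at least $1-\delta_0$ for small $\epsilon$, we have $|x_n-x_{n'}|\le\omega$ whenever $|n-n'|\le\tau N$.*

*Proof.* Take any sequence $\epsilon\to0$ and any sequence in $\Theta$. Pass to a subsequence along which $(\Sigma,b,\alpha)$ converges. Fact (H1) gives a martingale–coboundary decomposition of $v$ with uniform bounds, so the invariance principle holds along this subsequence [14]. Since the forcing is additive, the slow path converges in law to a nondegenerate diffusion (1.2).

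It remains to show that, almost surely, no $\beta\ne0$ makes $G(X(t))\beta$ constant on a given time interval. Take $p+1$ increasing times in the interval. Suppose some $\beta\neq0$ gives equal values at the first $j$ of them, and select one such $\beta$ measurably. The position at the next time has a conditional density, so by Assumption 1.3(4) this $\beta$ almost surely gives a different value there. The dimension of the space of admissible $\beta$ therefore drops at each step until it is zero. ∎

The estimators use $G$ only near the path. By the first bound of Lemma 5.2, we may therefore assume that $G$ is bounded when proving Theorem 4.1.

Two propositions lead to the upper bound. For $c\in\mathbb R^k$ write $\mathbf c=(c,\dots,c)$ and $\Psi_c=\bar\pi\circ(\Phi+\mathbf c)$. Call the pilot *good* if $\epsilon|\bar\alpha-\alpha|\le h^s\log N$ and if, for all $|c|\le h^s\log^2N$, the following hold. The map $\Psi_c$ is a diffeomorphism, $\Psi_c$ and its inverse obey a fixed $C^s$ bound, and
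$$\sup\operatorname{dist}(\Psi_c\circ f,\bar f\circ\Psi_c)+\|w+c-\bar w\circ\Psi_c\|_\infty\le h^s\log^3N.\tag{5.1}$$

**Proposition 5.3.** *The pilot is good with probability tending to one.*

**Proposition 5.4.** *Fix a good pilot and $|c|\le h^s\log^2N$. Let $Z(y,c)$ be the block statistic of the sequence $u_j=w(f^jy)+c$. Then:*

*(a) $Z(\cdot,c)$ has oscillation $\lesssim\epsilon^\gamma$ and Lipschitz constant at most $e^{CJ}$.*

*(b) Changing each $u_j$ by an amount $\lesssim\epsilon h^s$ changes $Z$ by an amount $\lesssim\epsilon^{1+\gamma}$.*

*(c) $\big|\int Z(y,c)\,\mu(dy)-\mathbb EQ\big|\lesssim\epsilon^{1+\gamma}$, with $\mathbb EQ$ as in (2.3).*

Two further propositions lead to the lower bound. Let $F(f,w)$ denote either the first component of $\mu(w)$, or the entry $\Sigma_{11}$ computed from $w-\mu(w)$. Let $e$ be a unit eigenvector for the largest eigenvalue $\Lambda$ of $A$.

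**Proposition 5.5.** *For $v_0$ in an open dense set there are $\xi_0\in\mathbb Z^d$ and $\Gamma\ne0$ with the following property. Let $\xi=A^j\xi_0$ and $q=|\xi|$. Suppose that $\theta\ge N^{-C}$, $q\ge N^{1/C}$ and $\theta q\le N^{-1/2}$. Put*
$$f_\theta(y)=Ay+\theta\sin(2\pi\xi\cdot y)\,e,\qquad \kappa=2\pi\theta\,\xi\cdot e/\Lambda .$$
*Then $|\kappa|\asymp\theta q$, and:*

*(a) As $N\to\infty$ and $w\to v_0$ in $C^1$,*
$$F(f_\theta,w)-F(A,w)=(\Gamma+o(1))\kappa,\qquad \mu_{f_\theta}(w)-\textstyle\int w\,dy=O(\kappa).$$

*(b) Stationary orbits $y_n$ of $f_\theta$ and $z_n$ of $A$ can be coupled so that $\max_{n\le N}\operatorname{dist}(y_n,z_n)\le C\theta$ with probability at least $1-C\theta q\sqrt N$.*

**Proposition 5.6.** *Fix $\eta>0$ and put*
$$h_0=\lceil N^{1/d+\eta}\rceil^{-1},\qquad \sigma_0=h_0^s/\log N,\qquad \theta=\sigma_0N^{-1/2}/\log N .$$
*There is a mean zero Gaussian field $\Xi:\mathbb T^d\to\mathbb R^k$ such that $w=v_0+\Xi$ has these properties.*

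*(a) $\|\Xi\|_{C^s}\to0$ in probability. The standard deviations of $\int w\,dy$ and of $F(A,w)$ are $o(\theta)$.*

*(b) With probability tending to one, a stationary orbit $z_n$ of $A$ is such that the following holds. Uniformly over points $y_n$ with $\operatorname{dist}(y_n,z_n)\le C\theta$, the laws under $\Xi$ of $(w(y_n))_{n\le N}$ and $(w(z_n))_{n\le N}$ are $o(1)$ apart in total variation.*

## 6 Proof of Propositions 5.3–5.6

### 6.1 Proof of Proposition 5.3

Work on the events of Lemma 5.2, with $\omega$ to be chosen. Divide the indices used by the pilot into windows of length about $\tau N/2$.

In each window the points $y_n$ are $h$-dense, with probability tending to one. To see this, test the orbit at times $2g$ apart against a Lipschitz bump supported in a ball of radius $h/2$. By (H1), each trial succeeds with conditional probability at least $ch^D$, up to negligible errors. The probability that all trials fail is negligible, because $Nh^D/g\ge\log^4N$. Now take a union bound over $O(h^{-d})$ balls.

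Put $\Delta=\epsilon|\alpha-\bar\alpha|\le C\epsilon$ and $\delta=\Delta\omega+h^s$. For a window $I$ with first index $n_I$, let $c_I=\epsilon G(x_{n_I})(\alpha-\bar\alpha)$. By (2.1) and the definition of the pilot, for each $n\in I$ there is $\bar y_n$ with
$$\Phi^+(y_n)+\mathbf c_I=\bar\Phi^+(\bar y_n)+O(\delta).$$
By density, $\Psi_{c_I}$ is defined on all of $\mathbb T^d$, and $\Psi_{c_I}(y_n)=\bar y_n+O(\delta)$.

The function
$$E_c=\Phi^++\mathbf c-\bar\Phi^+\circ\Psi_c$$
is bounded in $C^s$. For $c=c_I$ it is $O(\delta)$ at the points $y_n$, $n\in I$. Lemma 5.1 gives
$$\|E_{c_I}\|_\infty\le C\delta,\qquad \|DE_{c_I}\|_\infty=o(1).\tag{6.1}$$

Whenever $DE_c$ is small, $\Psi_c$ is a diffeomorphism with inverse bounded in $C^s$. Indeed, let $E'$ denote the first $m$ components of $E_c$. Then $D\bar\Phi\,D\Psi_c=D\Phi-DE'$, so $D\Psi_c$ is uniformly invertible. If $\Psi_c(y)=\Psi_c(y')$, then $\Phi(y)-\Phi(y')=E'(y)-E'(y')$. This forces $y=y'$, because $\Phi$ is uniformly bi-Lipschitz.

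In particular $\Psi_{c_I}$ is onto. Hence $\Phi(\mathbb T^d)+\mathbf c_I$ is within Hausdorff distance $C\delta$ of $\bar\Phi(\mathbb T^d)$, for every $I$. The Hausdorff distance between a compact set and a translate of it equals the length of the translation. So $|c_I-c_{I'}|\le C\delta$ for all windows $I,I'$.

By Lemma 5.2 it follows that
$$a_0\Delta\le C(\Delta\omega+h^s),$$
with $C$ independent of $\omega$. Choosing $\omega=a_0/(2C)$ gives $\Delta=O(h^s)$, and therefore $c_I=O(h^s)$.

Since $E_c-E_{c_I}=O(|c-c_I|)$, we get $\|E_c\|_\infty=O(h^s\log^2N)$ for all $|c|\le h^s\log^2N$. By interpolation $DE_c$ is small, so each $\Psi_c$ is a diffeomorphism as required.

The first component of $E_c$ is $w+c-\bar w\circ\Psi_c$. Its last $m$ components are $\Phi\circ f+\mathbf c-\bar\Phi\circ\bar f\circ\Psi_c$. Applying $\bar\pi$ to the two terms of this difference completes the proof of (5.1). Finally, $\delta_0$ was arbitrary. ∎

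### 6.2 Proof of Proposition 5.4

The case $\gamma=0$ is immediate, so let $\gamma>0$. Write $\Psi=\Psi_c$, so that $z_j=\Psi(f^jy)$. By (5.1),
$$\operatorname{dist}(z_j,\bar fz_{j-1})+|u_j-\bar w(z_j)|\lesssim h^s .$$
Since $\|P_j\|_\infty\lesssim1$, the Lipschitz constant of $K_\ell P_j$ is $\lesssim1/\ell$. Its dependence on $z_0,\dots,z_{j-1}$ is Lipschitz with constant $\lesssim1$.

Hence the last two terms of (2.4) are $\lesssim h^s/\ell$, while the first is constant. Also, $Z$ is a Lipschitz function of the $u_j$ with constant $\lesssim1/\ell$. Parts (a) and (b) follow from (2.2) and the bound $e^{Cj}$ on the Lipschitz constant of $f^j$.

For (c), note that $P_j(\bar fz_{j-1})=P_{j-1}(z_{j-1})$ and $P_J(z_J)=P(z_0,\dots,z_J)$. Telescoping gives the exact identity
$$Z-Q=\Big[\int P_0\,dz-P_0(z_0)\Big]-\sum_{j=1}^J\Big[(I-K_\ell)P_j(z_j)-(I-K_\ell)P_j(\bar fz_{j-1})\Big].\tag{6.2}$$
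We take expectations with $y\sim\mu$.

By (5.1) and interpolation, $\Psi f\Psi^{-1}$ is $o(1)$-close to $\bar f$ in $C^1$. In the Anosov case, $\Psi$ therefore sends unstable manifolds of $f$ to manifolds whose tangent spaces are close to the unstable bundle of $\bar f$.

We have $P_0=\varphi\circ\bar f^{J-M}$ with $\|\varphi\|_{\rm Lip}\le e^{CM}$. Apply (H3) for $\bar f$, once to Lebesgue measure and once to $\Psi_*\mu$. The first bracket in (6.2) then has expectation $O(\lambda^{J-M}e^{CM})$, which is negligible.

Since $Q$ is a polynomial of degree at most two, each entry of $P_j(z)$ is a linear combination of products $B\psi(z)$, with coefficients whose absolute sum is $\lesssim1$. Here:

- $B$ is a product of at most two components of $\bar w\circ\Psi(f^iy)$, with $i\le j-1$;
- $\psi$ is a product of at most two components of $\bar w\circ\bar f^a$, with $a\ge0$.

Let $\zeta$ be either $z_j$ or $\bar fz_{j-1}$, and define the signed measure $\nu=\mathbb E[B\delta_\zeta]$. We claim that
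$$\mathcal R(a)=\int\psi(z+a)\,\nu(dz)\quad\text{is bounded in }C^{s-1}\text{ on a fixed neighbourhood of }a=0,\tag{6.3}$$
uniformly in all the indices.

*Expanding case.* The measure $\nu$ is the image, under $\Psi$ or $\bar f\circ\Psi$, of a density of the form $\mathcal L^{n_2}\big(W_2\,\mathcal L^{n_1}(W_1\rho)\big)$. Here $\rho$ is the invariant density and $W_1,W_2$ are bounded in $C^s$. By (H2), $\nu$ has a density bounded in $C^{s-1}$. Since $\psi$ is bounded, (6.3) follows by moving the translation onto this density.

*Anosov case.* Call a *piece* a compactly supported density, bounded in $C^{s-1}$, on a uniformly $C^s$ embedded disc of small fixed diameter.

Disintegrate $\mu$ along local unstable manifolds, using a smooth partition of unity. As a function of $f^jy$, or of $f^{j-1}y$, the weight $B$ involves only nonpositive iterates of $f$. By (H2) it is uniformly smooth along these manifolds. Thus $\nu$ is an integral of pieces, against a measure of bounded mass, and these pieces are nearly tangent to the unstable bundle of $\bar f$.

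Likewise, $\psi$ involves only nonnegative iterates of $\bar f$. So $\psi(z')\,dz'$ is an integral of pieces carried by stable manifolds of $\bar f$.

The continuous function $\mathcal R$ is the density of the image of $\nu(dz)\otimes\psi(z')dz'$ under $(z,z')\mapsto z'-z$. Consider one piece of each kind. If they are not close to each other, they contribute nothing near $a=0$. If they are close, their discs have complementary dimensions and are uniformly transversal. On the product of the two discs, the map $(z,z')\mapsto z'-z$ is then a $C^s$ diffeomorphism onto its image, with uniform bounds. By change of variables their contribution is a compactly supported function bounded in $C^{s-1}$. Integrating over pairs of pieces proves (6.3).

The moment conditions on $K$ now give
$$\big|\mathbb E[B\,(I-K_\ell)\psi(\zeta)]\big|=\Big|\mathcal R(0)-\int K(a)\mathcal R(\ell a)\,da\Big|\le C\ell^{s-1}.$$
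Summing in (6.2) and using (2.2) proves (c). ∎

### 6.3 Proof of Proposition 5.5

Choose $\xi_*\in\mathbb Z^d$ with $\xi_*\cdot e\neq0$. Take $\xi_0=\xi_*$ if $F$ is the mean, and $\xi_0=2\xi_*$ if $F$ is $\Sigma_{11}$. Then $q\asymp\Lambda^j\asymp|\xi\cdot e|$, so $|\kappa|\asymp\theta q$.

Put $\psi_0(z)=\cos(2\pi\xi_0\cdot z)$, and let $v_{01}$ be the first component of $v_0$. In the two cases define, respectively,
$$\Gamma=-D^2\mathcal P(0)(v_{01},\psi_0),\qquad \Gamma=-\tfrac12D^3\mathcal P(0)(v_{01},v_{01},\psi_0).$$
These are continuous linear and quadratic forms in $v_0$. Neither vanishes when $v_{01}=\cos(2\pi\xi_*\cdot z)$. Indeed, in the formula of (H4) every term is then the integral of a product of cosines, and so is nonnegative, while each diagonal term equals $\frac12$ or $\frac14$. Hence $\Gamma\neq0$ on an open dense set.

By structural stability there is a homeomorphism $H$ with $f_\theta\circ H=H\circ A$ and $\|H-\mathrm{id}\|_\infty\le C\theta$. Its Hölder exponent and constant are uniform.

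The perturbation points along $e$, so $f_\theta$ preserves the unstable subspace of $A$. Its unstable Jacobian is a constant times $1+\kappa\cos(2\pi\xi\cdot y)$. Therefore $\mu_{f_\theta}$ is the image under $H$ of the equilibrium state of $A$ for the potential
$$-\log\big(1+\kappa\cos(2\pi\xi\cdot H(z))\big)=-\kappa\,\psi_0(A^jz)+r(z),\qquad \|r\|_\infty\le C\kappa^2 .$$

In a fixed Hölder space, the norms of $r$ and of $w\circ H-w$ are at most a power of $N$. Their supremum norms are $O(\kappa^2)$ and $O(\theta)$, and both of these are smaller than $|\kappa|$ by a power of $N$. By interpolation, if $\varrho>0$ is small enough,
$$\|r\|_{C^\varrho}+\|w\circ H-w\|_{C^\varrho}=o(|\kappa|).$$

The function $\psi_0\circ A^j$ is cohomologous to $\psi_0$. Hence $\mu_{f_\theta}=H_*\nu_\varphi$ with $\varphi=-\kappa\psi_0+r$. By (H4), $F(f_\theta,w)$ is an analytic function of $(\varphi,w\circ H)$. Expanding about $(0,w)$ proves (a).

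For (b), compare $\nu_\varphi$ and $\nu_0$ on the symbols with times in $[-g,N+g]$, or in $[0,N+g]$ in the expanding case. Apply the chain rule for relative entropy, starting from the last symbol. By (H4), each conditional distribution is $1+O(\kappa)$ times its counterpart under $\nu_0$, and so contributes $O(\kappa^2)$.

By Pinsker's inequality, the two words can be coupled to agree with probability at least $1-C|\kappa|\sqrt N$. When they agree, the two $A$-orbits are negligibly close up to time $N$. Applying $H$ to the first of them proves (b). ∎

### 6.4 Proof of Proposition 5.6

Let $m_0=\lceil2/(\eta d)\rceil$. Let $\chi$ be smooth, equal to one on $[-\frac12,\frac12]^d$ and supported in $[-1,1]^d$. For points $o$ of the grid of mesh $h_0$ and multi-indices $|\beta|\le m_0$, put
$$\phi_{o,\beta}(y)=\sigma_0\,\chi\Big(\frac{y-o}{h_0}\Big)\Big(\frac{y-o}{h_0}\Big)^\beta .$$
Define $\Xi=\sum a_{o,\beta}\phi_{o,\beta}$, with independent standard Gaussian vectors $a_{o,\beta}\in\mathbb R^k$.

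*Part (a).* We have $\|\Xi\|_{C^s}\le C\max|a_{o,\beta}|/\log N$, which tends to zero in $L^2$.

Split the sum in (1.2) at a large multiple of $\log N$. This shows that the derivative of $F(A,w)$ with respect to one coefficient is at most $C\|w\|_{C^1}\sigma_0h_0^d\log N$. The same bound holds for $\int w\,dy$. There are $O(h_0^{-d})$ coefficients. By the Gaussian Poincaré inequality, the standard deviations are $O(\sigma_0h_0^{d/2}\log N)=o(\theta)$.

*Part (b).* We first control the close returns of the orbit. Put $r_0=2\sqrt d\,h_0$. Call $i\ne n$ a *neighbour* of $n$ if $\operatorname{dist}(z_i,z_n)\le r_0$, and set
$$\Pi_n=\prod_{i\text{ neighbour of }n}\Big(\frac{r_0}{\operatorname{dist}(z_i,z_n)}\Big)^2 .$$
We claim that, with probability tending to one,
$$\text{each index has fewer than }m_0\text{ neighbours,}\qquad \sum_n\Pi_n\le N\log N.\tag{6.4}$$

For $i\ne n$ the integer matrix $A^i-A^n$ is nonsingular, so $z_i-z_n$ is uniform on $\mathbb T^d$. Consider the event that no two points are within $N^{-2}$, and that no two points with $|i-n|\le g$ are within $2r_0$. Its complement has probability $O(N^{2-2d}+Ngh_0^d)=o(1)$.

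Choose a nonnegative function $\Omega$, with Lipschitz norm polynomial in $N$, such that
$$\Omega(z)\ge\Big(\frac{r_0}{\max(|z|,N^{-2})}\Big)^2\ \text{ for }|z|\le r_0,\qquad \int\Omega\le Ch_0^d\log N .$$
This is possible because $d\ge2$. Let $T_j$ be the sum of $\prod_{a=1}^j\Omega(z_{i_a}-z_n)$ over all tuples $(n,i_1,\dots,i_j)$ whose entries are pairwise more than $g$ apart.

By successive conditioning in (H1), the points of such a tuple may be treated as independent, with a negligible error. Hence
$$\mathbb ET_j\le CN(N^{-\eta d}\log N)^j,\qquad 0\le j\le m_0.$$
On the event above, an index with $m_0$ neighbours would force $T_{m_0}\ge1$. If there is no such index, then $\sum_n\Pi_n\le\sum_{j<m_0}T_j$. Markov's inequality now gives (6.4).

Assume (6.4). Let $\mathsf E_z$ map a vector of coefficients to the values of the corresponding field at $z_0,\dots,z_N$. For each $n$, let $o$ be a grid point nearest to $z_n$, and consider
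$$\chi\Big(\frac{y-o}{h_0}\Big)\prod_{i\text{ neighbour of }n}\frac{(y-z_i)\cdot(z_n-z_i)}{|z_n-z_i|^2}.$$
This function equals one at $z_n$ and vanishes at every other $z_i$. It is a combination of the $\phi_{o,\beta}$ whose coefficient vector has squared norm at most $C\Pi_n/\sigma_0^2$. At most $m_0$ indices share the same $o$. These functions therefore define a right inverse $\mathsf R$ of $\mathsf E_z$, with
$$|\mathsf Ru|^2\le C\sigma_0^{-2}\sum_n\Pi_n|u_n|^2.\tag{6.5}$$

Put $\mathsf S=\mathsf R(\mathsf E_y-\mathsf E_z)$ and $\mathsf m=\mathsf R\big(v_0(y_n)-v_0(z_n)\big)_n$. Then
$$(w(z_n))_n=(v_0(z_n))_n+\mathsf E_za,$$
$$(w(y_n))_n=(v_0(z_n))_n+\mathsf E_z\big[(I+\mathsf S)a+\mathsf m\big].$$
Each point meets the supports of boundedly many basis functions, and these have Lipschitz constants $O(\sigma_0/h_0)$. So (6.4) and (6.5) give
$$|\mathsf m|^2\le C\frac{\theta^2N\log N}{\sigma_0^2}\to0,\qquad \|\mathsf S\|_{HS}^2\le C\frac{\theta^2N\log N}{h_0^2}\to0 .$$
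By the formula for Gaussian relative entropy and Pinsker's inequality, the laws of $a$ and $(I+\mathsf S)a+\mathsf m$ are within $C(|\mathsf m|+\|\mathsf S\|_{HS})$ in total variation. This proves (b). ∎

## 7 Proof of Main Theorems

### 7.1 Proof of Theorem 4.1

The two halves of a deterministic orbit are not independent, so we first arrange the required measurability.

By (H1) and Gronwall's inequality, $x_n$ is negligibly close to an $\mathcal F_{n+g}$-measurable point. Because the grid has a random offset, the two points are rounded to the same value for all $n\le N/2$, outside an event of negligible probability. Adjoin the offset to the filtration. We may then take the pilot to be $\mathcal F_{\lceil N/2\rceil+g}$-measurable.

Whether the pilot is good depends only on the pilot and the true parameters. By Proposition 5.3 we may condition on a good pilot.

Put $\mathcal G_i=\mathcal F_{t_i-g}$. Let $\tilde x_i$ be a $\mathcal G_i$-measurable point negligibly close to $x_{t_i-2g}$. Let $\tilde y_i$ be a $\mathcal G_{i+1}$-measurable point within $C\lambda^g$ of $y_{t_i}$. Set $c_i=\epsilon G(\tilde x_i)(\alpha-\bar\alpha)$.

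Throughout the $i$th block, $|x_n-\tilde x_i|\le C\epsilon g$. So (2.1) gives
$$|u_n(\bar\alpha)-w(y_n)-c_i|\lesssim\epsilon h^s .$$
Since $e^{CJ}\lambda^g$ is negligible, Proposition 5.4(a),(b) yield
$$|Z_i-Z(\tilde y_i,c_i)|\lesssim\epsilon^{1+\gamma}.$$
For the same reason, (H1) shows that $\mathbb E[Z(\tilde y_i,c_i)\mid\mathcal G_i]$ differs negligibly from $\int Z(y,c_i)\,\mu(dy)$.

Combining this with Proposition 5.4(a),(c) and (2.3), we obtain
$$Z_i^\Sigma=\Sigma+\zeta_i^\Sigma+r_i^\Sigma,\qquad Z_i^b=\epsilon\big(b+G(x_{t_i})(\alpha-\bar\alpha)\big)+\zeta_i^b+r_i^b.\tag{7.1}$$
Here the $\zeta_i$ are martingale differences with $|\zeta_i|\lesssim\epsilon^\gamma$, and $|r_i|\lesssim\epsilon^{1+\gamma}$.

Since $n_*^{-1/2}\lesssim\epsilon$, the average of the $\zeta_i^\Sigma$ has $L^2$ norm $\lesssim\epsilon^{1+\gamma}$. This proves the bound for $\widehat\Sigma$.

By (7.1), the error of the drift estimator is
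$$\frac1\epsilon\Big(\frac1{n_*}\sum_iX_i^TX_i\Big)^{-1}\frac1{n_*}\sum_iX_i^T(\zeta_i^b+r_i^b).$$
The inverse matrix is bounded in probability, by Lemma 5.2. In the term containing $\zeta_i^b$, replace $X_i$ by $(I,G(\tilde x_i))$. This costs an amount $\lesssim\epsilon\cdot\epsilon^\gamma$ and makes the sum a martingale. The last average therefore has $L^2$ norm $\lesssim\epsilon^{1+\gamma}$.

Allowing one further logarithmic factor makes the probabilities tend to one. ∎

### 7.2 Proof of Theorem 4.2

Take $v_0$ in the intersection of the two open dense sets given by Proposition 5.5, one for each choice of $F$. Fix a small $\eta'>0$, and take $\theta$ and $\Xi$ from Proposition 5.6 with $\eta'$ in place of $\eta$.

Let $c_1>0$ be a small constant. Choose the largest $j$ for which $q=|A^j\xi_0|$ satisfies
$$q\le\min\big\{(\theta\log N)^{-1/s},\ c_1(\theta\sqrt N)^{-1}\big\}.$$
Then $q$ is at least a positive power of $N$, and $f_\theta\to A$ in $C^s$. Moreover
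$$|\kappa|\asymp\min\big\{\theta^{1-1/s}(\log N)^{-1/s},\ c_1N^{-1/2}\big\}.\tag{7.2}$$
Up to logarithmic factors, the first entry in (7.2) is $\epsilon$ raised to the power
$$1+\frac{2(s-1)}d-\frac1s+2(s-1)\eta'.$$
Thus $|\kappa|\ge c\,\epsilon^{1+\gamma+\eta}$ when $\eta'$ is small. If $2s(s-1)<d$ and $\eta'$ is small, the second entry is the minimum, and $|\kappa|\ge c\,\epsilon$.

Define two priors. The map is $f=A$ under the first and $f=f_\theta$ under the second. Under both, put
$$w=v_0+\Xi,\qquad v=w-\mu_f(w),\qquad b=\mu_f(w)/\epsilon,\qquad \alpha=0 .$$
By Propositions 5.5(a) and 5.6(a), the parameter belongs to $\Theta$ with probability tending to one, provided $c_1$ is small.

The same propositions, together with $\theta=o(|\kappa|)$, give a deterministic number $F_*$ such that
$$F=F_*+o_{\mathbb P}(|\kappa|)\ \text{ under the first prior},\qquad F=F_*+\Gamma\kappa+o_{\mathbb P}(|\kappa|)\ \text{ under the second}.$$

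The observed path is a function of $(w(y_n))_{n<N}$. Couple the two orbits as in Proposition 5.5(b), independently of $\Xi$, and apply Proposition 5.6(b) conditionally on them. The two laws of the data are then within $Cc_1+o(1)$ in total variation. This is at most $\frac12$ when $c_1$ is small.

Any estimator of $F$ gives a test between the two priors, by choosing the nearer of $F_*$ and $F_*+\Gamma\kappa$. The error probabilities of this test add up to at least $\frac12$. So under one of the priors the estimator errs by at least $|\Gamma\kappa|/3$ with probability at least $\frac14-o(1)$.

Taking $F=\Sigma_{11}$ gives the first assertion, and taking $F=\epsilon b_1$ gives the second. ∎

### 7.3 Proof of Corollary 4.3

Hyperbolicity, the embedding property and positivity of $\Sigma$ persist on a small ball. If $A$ is expanding, then $D=d$ by (H2), and the two theorems match.

Let $A$ be Anosov. On a small ball $|\det Df|\le e^\delta$, where $\delta\to0$ with the radius. Apply (H3) to Lebesgue measure and a Lipschitz bump supported in $B(y,r)$. This gives
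$$\mu(B(y,r))\ge c\,e^{-n\delta}r^d-C\lambda^n/r .$$
Taking $n$ to be a fixed large multiple of $\log(2/r)$ shows that $D=d+O(\delta)$ is admissible. The claims follow because $\gamma(s,D)$ is continuous in $D$. ∎

## 8 Conclusions and Future Work

We have determined the optimal exponents for fitting a homogenized equation to data driven by uniformly hyperbolic chaos. The main conclusions are these.

- If $2s(s-1)<d$, deterministic data allow the same rates as data from the limiting diffusion, and no better.
- If $2s(s-1)>d$, they allow strictly faster rates, and the drift can be identified on a bounded time interval.
- The smoothness needed for this gain grows only like $\sqrt{d/2}$.
- The gain comes from the finest time-scale of the data, which subsampling discards.

The results have limits, and these suggest further problems.

- The lower bound is proved near linear maps and loses an arbitrarily small power of $\epsilon$. It concerns $\Sigma$ and $b$; the parameter $\alpha$ may admit a faster rate. Consistency at $2s(s-1)=d$ is not decided.
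- On the circle our lower bound fails, because close returns carry more information there. The sharp exponent for strongly dissipative systems is also open.
- The pilot is defined by an exhaustive search and uses $s$, $D$ and $\mathcal C$. A practical and adaptive version would be valuable.
- The observations are exact. Proposition 5.4(b) tolerates very small errors, but we have not found the optimal rate as a function of the level of observational noise.
- Flows, nonuniformly hyperbolic dynamics, and feedback from the slow variable to the fast one are not covered.
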